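\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Cr{{\rm Cr}}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\PSL{{\rm PSL}}
\def\Aut{{\rm Aut}}
\def\Homeo{{\rm Homeo}}
\def\bA{{\mathbf A}}
\def\bP{{\mathbf P}}
\def\bZ{{\mathbf Z}}
\def\bQ{{\mathbf Q}}
\def\bC{{\mathbf C}}
\def\bF{{\mathbf F}}

\begin{document}

\title[The Cremona groups and compact manifolds]{The Cremona groups of rank at least two\\ act faithfully on no compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Cremona group of rank at least two over an algebraically closed or real closed field is nonembeddable in the homeomorphism group of any compact manifold, and that all actions of the complex plane Cremona group on compact manifolds are trivial. This is deduced from a general theorem on homeomorphisms normalizing the torsion subgroup of a torus. We also prove that the Cremona groups of rank at least two are linearly connected over all fields, including the finite ones.
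\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\Cr_n(k)$ be the Cremona group of rank $n$ over a field $k$, that is, the group of $k$-birational self-maps of the affine space $\bA^n$. The group $\Cr_1(\bC)=\PGL_2(\bC)$ is a transformation group of the Riemann sphere, and the group of polynomial automorphisms of $\bC^n$ is a transformation group of the sphere $S^{2n}$. For $n\geqslant 2$, the elements of $\Cr_n(\bC)$ have indeterminacy points. One may ask whether this group can nevertheless be realized by homeomorphisms of some compact manifold, if the dimension of the manifold is arbitrary and the realization is not required to respect any topology on the group.

This question belongs to the second of the three themes of V.\,L.\,Popov's paper \cite{Po18}. We answer it, and we also settle the case left open in the third theme, the connectedness of the Cremona groups.

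\subsection{}
Let $M$ be a compact connected $m$-dimensional topological manifold and let $B$ be the sum of its Betti numbers. Comparing the ranks of elementary $p$-subgroups with the bound of Mann and Su \cite{MS63}, Popov proved in \cite[Sect.\,3]{Po18} that, over an algebraically closed field of characteristic zero, $\Cr_n(k)$ is nonembeddable in $\Homeo(M)$ when
\begin{equation}\label{popov}
n>\frac{\sqrt{m^2+4m(m+1)B}+m}{2}+\log_2B.
\end{equation}
For a given $n$, this concerns only manifolds of dimension less than $n$ with small Betti numbers. In a different direction, Cerveau and D\'eserti \cite{CD13} proved that $\Cr_2(\bC)$ is nonembeddable in $\GL_d(\bC)$ for every $d$.

In Section \ref{cremona} we show that \eqref{popov} can be replaced by $n\geqslant 2$. More precisely (Theorem \ref{main} and its Corollaries), let $k$ be algebraically closed of characteristic zero or real closed, and let $M$ be a manifold of any dimension whose homology is finitely generated. Then, for $n\geqslant 2$, {\it every homomorphism of abstract groups $\Cr_n(k)\to\Homeo(M)$ is trivial on $\PGL_{n+1}(k)$}. Consequently, {\it every action of $\Cr_2(\bC)$ on $M$ is trivial}, and no group $\Cr_n(\bC)$, $n\geqslant 2$, is embeddable in the automorphism group of a complex algebraic variety. For homologically trivial actions, no finiteness condition on $M$ is needed.

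For an arbitrary field of characteristic zero, such as $\bQ$, we obtain less: a faithful action of $\Cr_n(k)$ on such a manifold requires $\dim (M)\geqslant 2^{n-1}$ (Theorem \ref{anyfield}). Thus, for all these fields, the right-hand side of \eqref{popov} can be replaced by $1+\log_2m$.

\subsection{}
The obstruction is not the size of finite subgroups, but the automorphisms that the Cremona group induces on them. The diagonal torus of $\Cr_2(\bC)$ is normalized by the group $\GL_2(\bZ)$ of monomial maps, which contains hyperbolic matrices. In Section \ref{top} we prove (Theorem \ref{eigen}) that such matrices are always visible in homology. Namely, suppose that a homeomorphism $g$ of a compact connected manifold normalizes a group of homeomorphisms $(\bQ/\bZ)^r$ and induces on it a matrix $A\in \GL_r(\bZ)$. Then each eigenvalue of $A$ other than a root of unity has a positive power that is an eigenvalue of $g$ on homology. This also implies that complex Kac--Moody groups of indefinite type have no faithful action on a compact connected manifold (Corollary \ref{KM}).

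The proof combines three classical tools: the exact sequences of P.\,A.\,Smith (see \cite[II.19]{Br97}), the shifted cyclic subgroups of Dade and Carlson \cite{Da78}, \cite{Ca83}, and Borel's formula for the dimensions of fixed sets \cite{Bo60}. The main point is to form the Smith sequences for an element of the group algebra that is an {\it eigenvector} of the normalizing homeomorphism. The eigenvalues can then be followed through these sequences.

\subsection{}
Section \ref{conn} concerns Serre's question on the connectedness of $\Cr_n(k)$ \cite[1.6]{Se10}. Linear connectedness was proved by Blanc \cite{Bl10} for algebraically closed fields and by Blanc and Zimmermann \cite{BZ18} for infinite fields; another proof is given in \cite[Sect.\,4]{Po18}. The proofs in \cite{BZ18} and \cite{Po18} contract a map to its differential at a $k$-point where it is a local isomorphism. Borisov's examples, reproduced in \cite{Po18}, show that over a finite field the affine space may contain no such point. We prove (Theorem \ref{connected}) that, for $n\geqslant 2$ and every field $k$, any two elements of $\Cr_n(k)$ are joined by an affine line.

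\subsection{Notations and conventions}\

\vskip 1mm

``Manifold'' means ``nonempty Hausdorff second countable topological manifold of pure dimension without boundary''. The results extend to manifolds with boundary by passing to the interior, which is dense and has the same homology.

An action on a manifold $M$ is a homomorphism of an abstract group to the group $\Homeo(M)$ of all homeomorphisms of $M$.

Cohomology means sheaf cohomology.

$P[q]$ is the kernel of multiplication by $q$ in an Abelian group $P$. A {\it hyperplane} of an elementary Abelian $p$-group is a subgroup of index $p$.

$x_1,\ldots,x_n$ are the coordinates on $\bA^n$, and $o$ is the origin. The groups $\PGL_{n+1}(k)=\Aut_k(\bP^n)$ and $\PGL_2(k)^n\subset\Aut_k((\bP^1)^n)$ are regarded as subgroups of $\Cr_n(k)$. For $n\geqslant 2$, so is $\Cr_2(k)$, acting on $x_1,x_2$.

\section{Homeomorphisms normalizing Abelian torsion groups}\label{top}

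In this section, $M$ is a connected manifold of dimension $m$.

\subsection{Terminology}
Let an Abelian group $P$ act on $M$. We say that $g\in\Homeo(M)$ {\it induces} the automorphism $\alpha$ of $P$ if
\[
g(a\cdot x)=\alpha(a)\cdot g(x)\quad\mbox{for all $a\in P$, $x\in M$}.
\]

Let $h$ be a linear operator on a vector space $W$, possibly infinite-dimensional, over a field $K$, and let $S\subset K$ be a finite set. We say that $h$ {\it has spectrum in} $S$ if $\prod_{\mu\in S}(h-\mu)$ is nilpotent. For $S=\varnothing$, this means that $W=0$. If $W'\to W\to W''$ is an exact sequence commuting with given operators, and the operators on $W'$ and $W''$ have spectra in $S'$ and $S''$, then the operator on $W$ has spectrum in $S'\cup S''$.

\subsection{Formulation of the results}

\begin{theorem}\label{eigen}
Let the group $T=(\bQ/\bZ)^r$ act faithfully on $M$, and let $g\in\Homeo(M)$ induce the automorphism of $T$ given by a matrix $A\in\GL_r(\bZ)$. Suppose that the operator $g_*$ on $H_*(M,\bZ)$ is annihilated by a monic polynomial $\Phi\in\bZ[z]$. If $\lambda\in\bC$ is an eigenvalue of $A$ that is not a root of unity, then
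\[
\Phi(\lambda^j)=0\quad\mbox{for some integer $j$ with $1\leqslant j\leqslant m/2+1$}.
\]
In particular, if $g$ acts trivially on $H_*(M,\bZ)$, then all eigenvalues of $A$ are roots of unity.
\end{theorem}

If $H_*(M,\bZ)$ is finitely generated, one can choose $\Phi$ so that each of its roots is a root of unity or an eigenvalue of $g_*$ on $H_*(M,\bC)$. Then $\lambda^j$ is such an eigenvalue.

The second result concerns one finite group. Recall that a {\it Singer cycle} in $\GL_r(\bF_2)$ is the multiplication by a generator of $\bF_{2^r}^\times$ on the space $\bF_{2^r}\cong\bF_2^r$.

\begin{theorem}\label{singer}
Let the group $(\bZ/2\bZ)^r$, $r\geqslant 2$, act nontrivially on $M$. If a Singer cycle is induced by a homeomorphism acting trivially on $H_*(M,\bZ)$, then $m\geqslant 2^{r-1}$.
\end{theorem}

These theorems are proved in Subsections \ref{pf1} and \ref{pf2}.

\subsection{Auxiliary statements}
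Fix a prime $p$ and an algebraic closure $K$ of $\bF_p$. Tensor products are taken over $\bF_p$. If $E$ is an elementary Abelian $p$-group and $v\in E\otimes K$, we call the smallest subgroup $V\subseteq E$ with $v\in V\otimes K$ the {\it support} of $v$. For a power $q>1$ of $p$, put
\begin{equation}\label{ej}
e_{2i}(q):=iq,\qquad e_{2i+1}(q):=iq+1\qquad (i\geqslant 0).
\end{equation}
Thus $e_j(q)$ is the sum of the first $j$ terms of $1,\,q-1,\,1,\,q-1,\ldots$

\begin{lemma}\label{shift}
Let $\alpha$ be an automorphism of $P=(\bZ/q\bZ)^r$ whose order is prime to $p$. Let $v\in P[p]\otimes K$ be an eigenvector of $\alpha$ with eigenvalue $\lambda$ and support $V$. Then the augmentation ideal $J$ of the group algebra $K[P]$ contains an element $t$ such that
\begin{enumerate}[\hskip 4.2mm\rm(a)]
\item $\alpha(t)=\lambda t$ and $t^q=0$;
\item $K[P/H]$ is a free $K[t]/(t^q)$-module for every subgroup $H\subset P$ not containing $V$.
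\end{enumerate}
\end{lemma}

\begin{proof}
Write $[a]$ for the element of $K[P]$ corresponding to $a\in P$. The map $[a]-1\mapsto a$ and the multiplication by $q/p$ define isomorphisms
\begin{equation}\label{JJ}
J/J^2\cong (P/pP)\otimes K\cong P[p]\otimes K,
\end{equation}
which are natural with respect to homomorphisms of free $\bZ/q\bZ$-modules. Since $\alpha$ acts semisimply on $J$, there is $t\in J$ with $\alpha(t)=\lambda t$ whose class corresponds to $v$. If $t=\sum c_a[a]$, then $t^q=\sum c_a^q=(\sum c_a)^q=0$. This proves (a).

Let $H$ not contain $V$. There is a homomorphism $\chi\colon P\to\bZ/q\bZ$ with $\chi(H)=0$ and $\chi(V)\neq 0$. It is surjective, since it does not vanish on $P[p]=(q/p)P$. Hence $P/H\cong\bZ/q\bZ\oplus B$, where $B=\ker(\chi)/H$. By the minimality of $V$, the map $\chi|_{P[p]}\otimes K$ does not kill $v$. In view of the naturality of \eqref{JJ}, the image of $t$ in $K[\bZ/q\bZ]$ generates the maximal ideal. Therefore $t$ and the augmentation ideal of $K[B]$ generate the maximal ideal of the finite-dimensional local algebra $K[P/H]$. It follows that the homomorphism
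\[
K[B][z]/(z^q)\to K[P/H],\quad z\mapsto t,
\]
is surjective. Both algebras have dimension $q|B|$, so it is an isomorphism. This proves (b).
\end{proof}

\begin{lemma}\label{smith}
Keep the notation of Lemma {\rm\ref{shift}}. Let $P$ act on $M$, let $g\in\Homeo(M)$ induce $\alpha$, and let the operator $g^*$ on $H^*(M,K)$ have spectrum in a finite set $S\subset K^\times$.
\begin{enumerate}[\hskip 4.2mm\rm(a)]
\item If $M^V=\varnothing$, then $\lambda^{e_j(q)}\in S$ for some $j$ with $1\leqslant j\leqslant m+1$.
\item If $q=p$ and $P=V$, then the operator $g^*$ on $H^0(M^V,K)$ has spectrum in the set
\begin{equation}\label{Sigma}
\Sigma:=\textstyle\bigcup_{j=0}^{m}\lambda^{-e_j(p)}S.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z:=M^V$. In both cases $Z$ is closed and $g$-stable, and $P$ acts on it trivially. Let $\pi\colon M\to X:=M/P$ be the orbit map. It is open and closed, and its fibers are finite. Hence the separable metrizable space $X$ has dimension $m$ \cite[\S1.12]{En78}, and the cohomology of every sheaf on $X$ vanishes in degrees $>m$ \cite[II.5.12]{Go58}.

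Let $\mathscr A$ and $\mathscr Z$ be the direct images on $X$ of the constant sheaves $K$ on $M$ and on $Z$. Then
\[
H^*(X,\mathscr A)=H^*(M,K),\qquad H^*(X,\mathscr Z)=H^*(Z,K).
\]
The Abelian group $P$ acts on $\mathscr A$ by pulling back functions, so $\mathscr A$ is a sheaf of $K[P]$-modules. Its stalk at $\pi(x)$ is isomorphic to $K[P/P_x]$, where $P_x$ is the stabilizer of $x$. Let $t$ be the element from Lemma \ref{shift}. If $x\notin Z$, this stalk is a free $K[t]/(t^q)$-module, and the stalk of $\mathscr Z$ is zero. If $x\in Z$, then $t$ acts on this stalk by zero, and the restriction $\mathscr A\to\mathscr Z$ is an isomorphism on it. Consequently, for $u\in\{1,q-1\}$, the sequence
\begin{equation}\label{seq}
0\to t^{q-u}\mathscr A\to\mathscr A\xrightarrow{\;(t^u,\,{\rm restriction})\;}t^u\mathscr A\oplus\mathscr Z\to 0
\end{equation}
is exact.

The homeomorphism $g$ descends to $X$, and the pullback $g^*$ acts on $\mathscr A$ and $\mathscr Z$ over this descent. The equality $g\circ a=\alpha(a)\circ g$ gives $a^*g^*=g^*\alpha(a)^*$ for $a\in P$, whence
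\[
t\,g^*=\lambda\, g^*t.
\]
Thus $g^*$ preserves the subsheaves $t^u\mathscr A$. The sequence \eqref{seq} becomes equivariant if $g$ acts by $\lambda^ug^*$ on the summand $t^u\mathscr A$ of the last term, and by $g^*$ everywhere else. We obtain equivariant exact sequences
\begin{equation}\label{long}
H^i(M,K)\to H^i(X,t^u\mathscr A)\oplus H^i(Z,K)\to H^{i+1}(X,t^{q-u}\mathscr A).
\end{equation}
Suppose that $g^*$ has spectrum in $S'$ on the last term of \eqref{long}. Then $g^*$ has spectrum in $\lambda^{-u}(S\cup S')$ on $H^i(X,t^u\mathscr A)$, and in $S\cup S'$ on $H^i(Z,K)$. For $i=m$, we can take $S'=\varnothing$. Descending on $i$ and alternating the two values of $u$, we conclude that, for $0\leqslant i\leqslant m+1$,
\begin{equation}\label{spec}
\mbox{$g^*$ has spectrum in }\ \textstyle\bigcup_{j=1}^{m+1-i}\lambda^{-e_j(q)}S\ \mbox{ on $H^i(X,t\mathscr A)$}.
\end{equation}

Statement (b) follows from \eqref{spec} for $i=1$ and \eqref{long} for $i=0$, $u=q-1$.

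Let $Z=\varnothing$. Then, by \eqref{seq}, the kernel of $t^{q-1}$ on $\mathscr A$ is $t\mathscr A$. The constant function $1$ lies in this kernel, so it is a nonzero $g^*$-fixed element of $H^0(X,t\mathscr A)$. Statement (a) now follows from \eqref{spec} for $i=0$.
\end{proof}

We need the following facts about an action of an elementary Abelian $p$-group $V$ on $M$; see \cite[Chap.\,V and Chap.\,XIII, Thm.\,4.3]{Bo60} and also \cite[Props.\,2.5, 3.3]{CMPS21}. For every subgroup $H\subseteq V$, the set $M^H$ is locally connected, and its components are cohomology manifolds over $\bF_p$. For $x\in M^V$, let $d_x(H)$ be the dimension of the component of $M^H$ containing $x$. Then $d_x(V)\leqslant d_x(H)$, and $d_x(V)<m$ if the action is nontrivial. Finally, {\it Borel's formula} states that
\begin{equation}\label{borel}
m-d_x(V)=\textstyle\sum_H\big(d_x(H)-d_x(V)\big),
\end{equation}
where $H$ runs over the hyperplanes of $V$. The action need not be faithful, since a hyperplane not containing its kernel contributes zero.

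\begin{lemma}\label{sparse}
In the situation of Lemma {\rm\ref{smith}(b)}, suppose that $V$ acts nontrivially and $M^V\neq\varnothing$. Then there are a hyperplane $H\subset V$ and a sequence
\begin{equation}\label{si}
s_i=\textstyle\sum_{\mu\in\Sigma}c_\mu\mu^i,\quad i\in\bZ,\qquad\mbox{where $c_\mu\in K$},
\end{equation}
with the following properties. If $N$ is the length of the $\alpha$-orbit of $H$, then $s_{i+N}=s_i$ for all $i$, and the number of nonzero terms among $s_0,\ldots,s_{N-1}$ is at least $1$ and at most $m$.
\end{lemma}

\begin{proof}
Fix $x\in M^V$. By \eqref{borel}, the number of hyperplanes $H$ with $d_x(H)>d_x(V)$ is at least $1$ and at most $m$. Choose one of them and define a function $\varphi\colon M^V\to K$ by
\[
\varphi(y):=\begin{cases}1&\mbox{if $d_y(H)>d_y(V)$},\\ 0&\mbox{otherwise}.\end{cases}
\]
It is constant on the components of $M^V$, which are open in $M^V$. So $\varphi\in H^0(M^V,K)$.

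Put $s_i:=\varphi(g^i(x))$. Since $g^i$ maps $M^{\alpha^{-i}(H)}$ onto $M^H$ and preserves $M^V$, we have $s_i\neq 0$ if and only if $d_x(\alpha^{-i}(H))>d_x(V)$. This gives the periodicity and the bounds on the number of nonzero terms.

Regard sequences as a $K[z]$-module, with $z$ acting by the shift of the index. By Lemma \ref{smith}(b), the sequence $(s_i)$ is annihilated by a power of $\prod_{\mu\in\Sigma}(z-\mu)$. It is also annihilated by $z^N-1$, which has no multiple roots, because $N$ divides the order of $\alpha$. Hence it is annihilated by $\prod_{\mu\in\Sigma}(z-\mu)$, and so has the form \eqref{si}.
\end{proof}

\subsection{Proof of Theorem \ref{eigen}}\label{pf1}
Arguing by contradiction, we choose a prime $p$ and a subgroup $V\subseteq T[p]$ for which Lemma \ref{smith}(a) forces a fixed point and Lemma \ref{sparse} forbids one.

\begin{proof}[Proof of Theorem {\rm\ref{eigen}}]
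Suppose that $\Phi(\lambda^j)\neq 0$ for $1\leqslant j\leqslant m/2+1$. Put $D:=(m+1)\deg(\Phi)$.

\vskip 1mm

(a) {\it The choice of $p$.} Let $L$ be the Galois closure of $\bQ(\lambda)$ over $\bQ$. There is $\sigma\in{\rm Gal}(L/\bQ)$ such that $\sigma(\lambda)/\lambda$ is not a root of unity. Indeed, otherwise a positive power of the algebraic unit $\lambda$ would be rational, and hence equal to $\pm1$. Therefore the algebraic integer
\[
\Delta:=\prod_{1\leqslant j\leqslant m/2+1}\Phi(\lambda^j)\;\prod_{1\leqslant N\leqslant mD}\big(\sigma(\lambda)^N-\lambda^N\big)
\]
is nonzero. By Chebotarev's theorem, there is an unramified prime $\mathfrak p$ of $L$, not dividing $\Delta$, whose Frobenius element is $\sigma$. Let $\bF_q\subset K$ be its residue field, $p$ the characteristic, and $\bar\lambda\in\bF_q^\times$ the residue of $\lambda$. Let $S$ be the set of nonzero roots of $\Phi$ in $K$. Then
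\begin{align}
\bar\lambda^j&\notin S&&\mbox{for $1\leqslant j\leqslant m/2+1$},\label{c1}\\
\bar\lambda^N&\notin\bF_p&&\mbox{for $1\leqslant N\leqslant mD$}.\label{c2}
\end{align}

By the universal coefficient theorem, $\Phi(g^*)^2=0$ on $H^*(M,K)$. Since $g^*$ is invertible, it has spectrum in $S$. Replace $g$ by $g^{q^b}$, where $b$ is so large that the automorphism $\alpha:=A^{q^b}$ of $T[q]\cong(\bZ/q\bZ)^r$ has order prime to $p$. Raising to the $q$th power preserves $S$ and fixes $\bar\lambda$. Hence the new operator $g^*$ still has spectrum in $S$, and $\alpha$ has an eigenvector $v\in T[p]\otimes K$ with eigenvalue $\bar\lambda$.

Let $V$ be the support of $v$. The space $V\otimes K$ is spanned by the conjugates of $v$ under ${\rm Gal}(K/\bF_p)$. So $V$ is $\alpha$-stable, and all eigenvalues of $\alpha$ on $V\otimes K$ are of the form $\bar\lambda^{p^i}$.

\vskip 1mm

(b) {\it The group $V$ has a fixed point.} Since $\bar\lambda^q=\bar\lambda$, formula \eqref{ej} gives $\bar\lambda^{e_j(q)}=\bar\lambda^{\lceil j/2\rceil}$. By \eqref{c1}, this element is not in $S$ for $1\leqslant j\leqslant m+1$. Lemma \ref{smith}(a), applied to $P=T[q]$, shows that $M^V\neq\varnothing$.

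\vskip 1mm

(c) {\it The contradiction.} Since $T$ acts faithfully, $V$ acts nontrivially. Apply Lemma \ref{sparse} to $V$, $\alpha|_V$, and $v$. By \eqref{Sigma}, we have $|\Sigma|\leqslant D$. The Vandermonde determinant shows that a nonzero sequence \eqref{si} cannot have $D$ consecutive zeros. As there are at most $m$ nonzero terms in a period, $N\leqslant mD$.

On the other hand, $\alpha^N$ preserves the hyperplane $H$, so it acts on the line $V/H$ and has an eigenvalue in $\bF_p$. By the description of the eigenvalues in (a), this implies $\bar\lambda^N\in\bF_p$, contrary to \eqref{c2}.

The last assertion of the theorem is the case $\Phi=z-1$.
\end{proof}

\subsection{Proof of Theorem \ref{singer}}\label{pf2}

\begin{proof}
Put $V:=(\bZ/2\bZ)^r$ and $N:=2^r-1$. The Singer cycle $\alpha$ has odd order $N$, acts irreducibly on $V$, and permutes its $N$ hyperplanes transitively. Let $v$ be an eigenvector of $\alpha$. Its support is $V$, and its eigenvalue $\lambda$ has order $N$. We apply the lemmas with $P=V$, $q=p=2$, and $S=\{1\}$. Here $e_j(2)=j$.

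If $M^V=\varnothing$, then Lemma \ref{smith}(a) gives $N\leqslant m+1$, so $m\geqslant 2^r-2\geqslant 2^{r-1}$.

If $M^V\neq\varnothing$, then the sequence from Lemma \ref{sparse} has the form $s_i=f(\lambda^{-i})$, where $f\in K[z]$ is a nonzero polynomial of degree at most $m$. It vanishes at no fewer than $N-m$ of the $N$ distinct points $\lambda^{-i}$. Hence $N-m\leqslant m$, and so $m\geqslant 2^{r-1}$.
\end{proof}

\subsection{Application:\;Kac--Moody groups}

\begin{corollary}\label{KM}
Let $G$ be the simply connected minimal Kac--Moody group over $\bC$ associated with an indecomposable generalized Cartan matrix of indefinite type. If $H_*(M,\bZ)$ is finitely generated, then $G$ is nonembeddable in $\Homeo(M)$.
\end{corollary}

\begin{proof}
The group $G$ is generated by copies of the additive group of $\bC$, so it has no nontrivial finite quotient. The automorphism group of a finitely generated Abelian group is residually finite. Hence every action of $G$ on $M$ is trivial on homology.

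The group $G$ contains the torus $Q^\vee\otimes_{\bZ}\bC^\times$, where $Q^\vee$ is the coroot lattice, and every element of the Weyl group is induced on this torus by an element of $G$ \cite{KP85}. By \cite{Ri94}, a Coxeter element has a real eigenvalue $>1$ on $Q^\vee$. By Theorem \ref{eigen}, the torsion subgroup of the torus cannot act faithfully.
\end{proof}

\section{Actions of the Cremona groups on manifolds}\label{cremona}

In this section, $n\geqslant 2$ and, unless stated otherwise, ${\rm char}\,k=0$. Manifolds are not assumed to be connected.

\subsection{The normal closure of the projective group}
Let ${\rm N}_n(k)$ be the normal closure of $\PGL_{n+1}(k)$ in $\Cr_n(k)$. The first assertion of the next lemma is contained in \cite[\S3.2]{BZ18}.

\begin{lemma}\label{normal}\
\begin{enumerate}[\hskip 4.2mm\rm(a)]
\item ${\rm N}_n(k)$ is the normal closure of $\PSL_{n+1}(k)$ in $\Cr_n(k)$. It has no nontrivial finite quotient and contains $\PSL_2(k)^n$.
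\item If a normal subgroup of ${\rm N}_n(k)$ contains a nontrivial element of $\PGL_{n+1}(k)$ or of $\PSL_2(k)^n$, then it contains $\PSL_{n+1}(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use that, for $d\geqslant 2$, the infinite group $\PSL_d(k)$ is simple and lies in every nontrivial normal subgroup of $\PGL_d(k)$.

(a) The map $(x_1,x_1x_2,x_3,\ldots,x_n)$ conjugates $(cx_1,c^{-1}x_2,x_3,\ldots,x_n)$ into $(cx_1,x_2,\ldots,x_n)$. The maps of the latter form, together with $\PSL_{n+1}(k)$, generate $\PGL_{n+1}(k)$. This proves the first assertion. Being generated by infinite simple subgroups, ${\rm N}_n(k)$ has no nontrivial finite quotient. Its intersection with each factor of $\PSL_2(k)^n$ is normal in this factor and contains the translations, so it is the whole factor.

(b) The first case is clear. In the second, let the subgroup contain $(h_1,\ldots,h_n)$ with $h_i\neq 1$. Taking a commutator with a suitable element of the $i$th factor, we see that it meets this factor nontrivially, and hence contains it. So it contains a nontrivial translation, and the first case applies.
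\end{proof}

\subsection{The nonembeddability theorem}
We consider the actions of $\Cr_n(k)$ on a manifold $M$ that satisfy at least one of the following conditions:
\begin{enumerate}[\hskip 4.2mm\rm(i)]
\item $H_*(M,\bZ)$ is finitely generated;
\item $\PGL_{n+1}(k)$ acts trivially on $H_*(M,\bZ)$.
\end{enumerate}
Condition (i) holds for compact manifolds, and (ii) for actions by homeomorphisms homotopic to the identity. In both cases ${\rm N}_n(k)$ {\it acts trivially on $H_*(M,\bZ)$} and, in particular, preserves every component of $M$. For (ii) this is obvious. For (i) it follows from Lemma \ref{normal}(a) and the residual finiteness of the automorphism group of $H_*(M,\bZ)$.

\begin{theorem}\label{main}
Suppose that $k$ contains $\zeta+\zeta^{-1}$ for every root of unity $\zeta$ in its algebraic closure; for instance, $k$ is algebraically closed or real closed. Then every action of $\Cr_n(k)$ on a manifold $M$ satisfying {\rm(i)} or {\rm(ii)} is trivial on ${\rm N}_n(k)$.
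\end{theorem}

\begin{proof}
Let $C={\rm SO}_2$ be the one-dimensional $k$-torus $x^2+y^2=1$. Both coordinates of its torsion points are of the form $(\zeta+\zeta^{-1})/2$. So all these points lie in $C(k)$, and they form a group $C_{\rm tors}\cong\bQ/\bZ$. Fix a $k$-birational isomorphism $C\dashrightarrow\bA^1$ and use it in both factors of $C^2$. The translations and the group automorphisms of $C^2$ then give an embedding
\[
C(k)^2\rtimes\GL_2(\bZ)\hookrightarrow\Cr_2(k)\subseteq\Cr_n(k).
\]

Under this embedding, $C(k)^2$ goes to $\PGL_2(k)^2$. The group $T:=C_{\rm tors}^2$ is divisible, and $\PGL_2(k)/\PSL_2(k)$ is annihilated by $2$. Hence $T\subset\PSL_2(k)^2\subset{\rm N}_n(k)$.

The matrix $\tau=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ goes to the transposition of $x_1$ and $x_2$, which is linear. Therefore, for $u=\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$, the image $g$ of the matrix
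\[
A:=\tau\cdot u\tau u^{-1}=\begin{pmatrix}1&-3\\3&-8\end{pmatrix}
\]
lies in ${\rm N}_n(k)$. The eigenvalues $(-7\pm3\sqrt5)/2$ of $A$ are not roots of unity.

Let $M'$ be a component of $M$. The group ${\rm N}_n(k)$ acts on $M'$, and $g$ induces $A$ on $T$ and acts trivially on $H_*(M',\bZ)$. By Theorem \ref{eigen}, the action of $T$ on $M'$ is not faithful. By Lemma \ref{normal}(b), the group $\PSL_{n+1}(k)$ acts trivially on $M'$. Since $M'$ is arbitrary, it acts trivially on $M$. By Lemma \ref{normal}(a), so does ${\rm N}_n(k)$.
\end{proof}

\begin{corollary}\label{noemb}
For $k$ as in Theorem {\rm\ref{main}} and $n\geqslant 2$, the group $\Cr_n(k)$ is nonembeddable
\begin{enumerate}[\hskip 4.2mm\rm(a)]
\item in the homeomorphism group of any manifold with finitely generated homology, in particular, of any compact manifold;
\item in the group of homeomorphisms homotopic to the identity of any manifold.
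\end{enumerate}
\end{corollary}

\begin{corollary}
If $k$ is algebraically closed, then every action of $\Cr_2(k)$ on a manifold with finitely generated homology is trivial.
\end{corollary}

\begin{proof}
By the Noether--Castelnuovo theorem, $\Cr_2(k)$ is generated by $\PGL_3(k)$ and the map $(1/x_1,1/x_2)$. The latter lies in $\PGL_2(k)^2=\PSL_2(k)^2$. So ${\rm N}_2(k)=\Cr_2(k)$ by Lemma \ref{normal}(a).
\end{proof}

\begin{corollary}
For $n\geqslant 2$, the group $\Cr_n(\bC)$ is nonembeddable in $\Aut(Y)$ for every irreducible complex algebraic variety $Y$. In particular, it is nonembeddable in $\Aut(\bA^d_{\bC})$ for every $d$.
\end{corollary}

\begin{proof}
The group $\Aut(Y)$ acts faithfully on the set of smooth complex points of $Y$, which is a manifold with finitely generated homology.
\end{proof}

\subsection{The case of an arbitrary field of characteristic zero}

\begin{theorem}\label{anyfield}
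Let $k$ be any field of characteristic zero. If $\dim(M)<2^{n-1}$, then every action of $\Cr_n(k)$ on $M$ satisfying {\rm(i)} or {\rm(ii)} is trivial on ${\rm N}_n(k)$.
\end{theorem}

\begin{proof}
The group $\GL_n(\bZ)$ of monomial maps normalizes the subgroup
\[
V:=\{(\pm x_1,\ldots,\pm x_n)\}\subset\PGL_{n+1}(k)
\]
and acts on it through the epimorphism $\GL_n(\bZ)\to\GL_n(\bF_2)$. The image of ${\rm N}_n(k)\cap\GL_n(\bZ)$ is a normal subgroup of $\GL_n(\bF_2)$. It contains the transposition of two coordinates, which over $\bF_2$ is a transvection. The transvections are conjugate and generate $\GL_n(\bF_2)$. Hence some element of ${\rm N}_n(k)$ induces a Singer cycle on $V$.

By Theorem \ref{singer}, the group $V$ acts trivially on every component of $M$. It remains to apply Lemma \ref{normal}.
\end{proof}

\subsection{Remarks about Theorems \ref{eigen} and \ref{main}}\

\vskip 1mm

(a) A homologically trivial homeomorphism can induce a {\it unipotent} matrix of infinite order. Let $S^1\times S^1$ act on $S^3\times S^1\subset\bC^2\times\bC$ by scalar multiplication in each factor. Then $(z,w)\mapsto(wz,w)$ is such a homeomorphism.

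(b) For $n\geqslant 3$, the group $\Cr_n(\bC)$ has a quotient of order $2$ \cite{BLZ21}. So it has nontrivial actions on compact manifolds, and ${\rm N}_n(k)$ cannot be replaced by $\Cr_n(k)$ in Theorem \ref{main}.

(c) Some homological condition is necessary in Theorem \ref{main}. If $k$ is countable, then $\Cr_n(k)$, like every countable group, is the group of deck transformations of a connected covering of the surface $\bC\setminus\bZ$.

(d) Corollary \ref{noemb}(a) holds for all fields of characteristic $p>0$ for a simpler reason. The maps $(x_1+f(x_2),x_2,\ldots,x_n)$ form an infinite elementary Abelian $p$-group, while the ranks of finite subgroups of $\Homeo(M)$ are bounded \cite{MS63}, \cite[Thm.\,1.8]{CMPS21}.

(e) Our proof of Theorem \ref{main} needs torsion of unbounded order. We do not know whether $\Cr_n(\bQ)$, $n\geqslant 2$, acts faithfully on some compact manifold of dimension at least $2^{n-1}$.

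\section{Linear connectedness over an arbitrary field}\label{conn}

In this section, $k$ is any field and $n\geqslant 2$.

\subsection{Formulation of the result}
Recall \cite{Se10}, \cite{BZ18} that a {\it $k$-morphism} $\varrho\colon\bA^1\to\Cr_n$ is a $k$-birational self-map of $\bA^1\times\bA^n$ over $\bA^1$ that restricts to an isomorphism between two open subsets, each meeting all the fibers over $\bA^1$. Its restriction to the fiber over $s$ is denoted by $\varrho(s)$.

\begin{theorem}\label{connected}
For any $\sigma,\tau\in\Cr_n(k)$, there is a $k$-morphism $\varrho\colon\bA^1\to\Cr_n$ with $\varrho(0)=\sigma$ and $\varrho(1)=\tau$.
\end{theorem}

Let $\Cr_n(k)^0$ be the set of the elements $\varrho(1)$ for all $k$-morphisms $\varrho$ with $\varrho(0)={\rm id}$. Since $k$-morphisms can be multiplied and inverted pointwise, it is a subgroup. We have to prove that it is the whole group.

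\subsection{Auxiliary statements}
Call a map {\it elementary} if it replaces one coordinate $x_i$ by $ax_i+b$ and leaves the others unchanged, where $a\neq 0$ and $b$ are rational functions over $k$ of the other coordinates. If $a=1$, we call it a {\it shear}.

\begin{lemma}\label{elem}
The group $\Cr_n(k)^0$ contains the elementary maps, the group $\GL_{n-1}(k(x_1))$ acting on $x_2,\ldots,x_n$, and the group $\PGL_{n+1}(k)$.
\end{lemma}

\begin{proof}
If $a\notin k$, then the function $1-s+sa$ is nonzero for every $s$ in the algebraic closure of $k$. So $x_i\mapsto(1-s+sa)x_i+sb$ is a $k$-morphism joining the identity to the given elementary map. If $a\in k$, the map is a product of two elementary maps with the coefficients $ax_j$ and $x_j^{-1}$, where $j\neq i$.

The group $\GL_{n-1}(k(x_1))$ is generated by elementary maps. The group $\PGL_{n+1}(k)$ is generated by diagonal maps, which are products of elementary ones, and by the transvections $I+cE_{ij}$, which lie on the lines $I+scE_{ij}$.
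\end{proof}

For $L=\{o\}$, the next lemma is the contraction argument of \cite{BZ18} and \cite{Po18}.

\begin{lemma}\label{contract}
Let $L\subset\bA^n$ be the origin or the $x_1$-axis. Suppose that $\theta\in\Cr_n(k)$ is a local isomorphism at the generic point of $L$ and restricts to the identity on $L$. Then $\theta\in\Cr_n(k)^0$.
\end{lemma}

\begin{proof}
Write the coordinates as $(x,y)$, where $L=\{y=0\}$; thus $x$ is absent or equal to $x_1$. Let $\mathscr O$ be the local ring of $\bA^n$ at the generic point of $L$. By assumption,
\[
\theta(x,y)=\big(\theta'(x,y),\,B(x,y)\,y\big),
\]
where $\theta'$ and the entries of the square matrix $B$ lie in $\mathscr O$, $\theta'(x,0)=x$, and $B(x,0)$ is invertible. Put
\[
\Theta(s,x,y):=\big(s,\,\theta'(x,sy),\,B(x,sy)\,y\big).
\]
The elements of $\mathscr O$ have denominators $h$ with $h(x,0)\neq 0$. Hence $\Theta$ is defined at the generic point of every fiber over $\bA^1$. On the fiber over $s\neq 0$, it is the conjugate of $\theta$ by $(x,sy)$. On the fiber over $0$, it is the birational map $\theta_0:=(x,B(x,0)y)$.

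The same construction applied to $\theta^{-1}$ gives $\Theta^{-1}$. Therefore $\Theta$ is a local isomorphism at the generic point of every fiber and fixes this point. So $\Theta$ is a $k$-morphism joining $\theta_0$ to $\theta$. By Lemma \ref{elem}, $\theta_0\in\Cr_n(k)^0$, and hence $\theta\in\Cr_n(k)^0$.
\end{proof}

\subsection{Proof of Theorem \ref{connected}}

\begin{proof}
Let $\sigma\in\Cr_n(k)$. It suffices to find $\alpha,\beta\in\Cr_n(k)^0$ such that $\beta\circ\sigma\circ\alpha$ satisfies the conditions of Lemma \ref{contract}.

\vskip 1mm

(a) {\it The case $n\geqslant 3$.} We use a $k(t)$-point instead of a $k$-point. The resulting curve is straightened by the usual method for rectifying subvarieties of codimension at least two (cf.\;\cite{MP09}).

Let $f\in k[x_1,\ldots,x_n]$ be a nonzero polynomial such that $\sigma$ is an open embedding on $\{f\neq0\}$. For $d>\deg(f)$, we have $f(t,t^d,\ldots,t^{d^{n-1}})\neq 0$. Put
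\[
\alpha:=(x_1,\,x_2+x_1^d,\,\ldots,\,x_n+x_1^{d^{n-1}}).
\]
Then $\sigma\circ\alpha$ is a local isomorphism at the generic point $(t,0,\ldots,0)$ of the $x_1$-axis. It takes this point to a point $\delta=(\delta_1,\ldots,\delta_n)\in k(t)^n$ with $k(\delta_1,\ldots,\delta_n)=k(t)$. We move $\delta$ to $(t,0,\ldots,0)$ by permutations of the coordinates and by shears defined at the current point. Such maps are local isomorphisms there, so their product is the required $\beta$. The current point is denoted by $\delta$ throughout.

Since the $\delta_i$ generate $k(t)$, one of them has nonzero derivative. We may assume that it is $\delta_1$. Then $k(t)$ is a finite separable extension of the {\it infinite} field $k(\delta_1)$. Any two distinct embeddings of $k(t)$ over $k(\delta_1)$ into an algebraic closure differ on one of $\delta_2,\ldots,\delta_n$. Hence all of them take distinct values on
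\[
\delta_2+c_3(\delta_1)\delta_3+\cdots+c_n(\delta_1)\delta_n
\]
for suitable rational functions $c_i$ over $k$: the tuple $(c_i(\delta_1))$ only has to avoid finitely many proper affine subspaces. After the shear $x_2\mapsto x_2+\sum_{i\geqslant3}c_i(x_1)x_i$, we therefore have $k(\delta_1,\delta_2)=k(t)$.

Now $t-\delta_3=b(\delta_1,\delta_2)$ for a rational function $b$ defined at $(\delta_1,\delta_2)$. After the shear $x_3\mapsto x_3+b(x_1,x_2)$, we have $\delta_3=t$. The shears $x_i\mapsto x_i-\delta_i(x_3)$, $i\neq 3$, make the other coordinates zero. It remains to transpose $x_1$ and $x_3$.

\vskip 1mm

(b) {\it The case $n=2$.} By the factorization theorem for regular surfaces \cite{Sh66}, we have $\sigma=\pi_2\circ\pi_1^{-1}$, where $\pi_1,\pi_2\colon Y\to\bP^2$ are compositions of blow-ups of closed points. Blowing up a closed point of a regular surface preserves the existence of a $k$-point. So there is $y\in Y(k)$.

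We claim that for every such composition $\pi\colon Y\to\bP^2$ and every $y\in Y(k)$, there is a $k$-birational map $c\colon Y\dashrightarrow\bA^2$ such that $c$ is a local isomorphism at $y$, $c(y)=o$, and $\pi\circ c^{-1}\in\Cr_2(k)^0$.

We use induction on the number of blow-ups. If there are none, we take $c\in\PGL_3(k)$. Otherwise, let $\varepsilon\colon Y\to Y'$ be the last blow-up, and let $c'$ be the map already found for the $k$-point $\varepsilon(y)$. If $\varepsilon(y)$ is not the center of $\varepsilon$, put $c:=c'\circ\varepsilon$. If it is the center, then $y$ is a $k$-rational tangent direction at $\varepsilon(y)$. Composing $c'$ with an element of $\GL_2(k)$, we may assume that $c'$ takes it to the direction of the $x_1$-axis. Then $c:=(x_1,x_2/x_1)\circ c'\circ\varepsilon$ is the standard chart of the blow-up at $y$. Since $(x_1,x_2/x_1)$ is elementary, the claim follows from Lemma \ref{elem}.

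Let $c_1$ and $c_2$ be such maps for $\pi_1$ and $\pi_2$ and the same point $y$. Then
\[
\sigma=(\pi_2\circ c_2^{-1})\circ(c_2\circ c_1^{-1})\circ(\pi_1\circ c_1^{-1})^{-1}.
\]
The outer factors lie in $\Cr_2(k)^0$. The middle one fixes $o$ and is a local isomorphism at $o$, as required.
\end{proof}

\end{document}
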